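\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\BB}{\mathbb B_{\mathrm{dR}}^+}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\sA}{\mathsf A}
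\newcommand{\an}{\mathrm{an}}
\newcommand{\ram}{\mathrm{ram}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}
\title[Non-archimedean hyperbolicity and local systems]{Non-archimedean hyperbolicity of varieties with a big local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the non-archimedean Green--Griffiths--Lang conjecture for smooth quasi-projective varieties whose fundamental group has a big reductive complex representation. If such a variety is of log general type, then rigid analytic maps from the punctured disc have no essential singularity unless they lie in a fixed proper subvariety. The ground field is any complete algebraically closed non-archimedean field of characteristic zero, for instance $\C_p$ for any $p$, and the representation need not come from geometry. In particular, a variety carrying a polarized complex variation of Hodge structure with quasi-finite period map is Borel hyperbolic over every such field. The main tool is a degree bound for subbundles of the flat bundles attached to de Rham local systems.
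\end{abstract}

\maketitle

\section{Introduction}

The Green--Griffiths--Lang conjecture predicts that a variety of log general type is hyperbolic away from a proper subvariety. We study its non-archimedean form, which goes back to Cherry \cite{Ch} and Javanpeykar--Vezzani \cite{JV}. Throughout, $K$ is an algebraically closed field of characteristic zero, complete for a non-trivial non-archimedean absolute value. We write $\D$ for the closed unit disc over $K$ and $\D^*=\D\setminus\{0\}$.

Let $U$ be a quasi-projective variety over $K$. An analytic map $\D^*\to U^{\an}$ \emph{extends} if it extends to a map from $\D$ to a projective compactification of $U$. The variety $U$ is \emph{$K$-analytically Borel hyperbolic} if all analytic maps to it from reduced finite type $K$-schemes are algebraic \cite{Sun}. It is \emph{$K$-analytically Brody hyperbolic} if all analytic maps to it from connected algebraic groups are constant \cite{JV}.

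Cherry \cite{Ch} and Morrow \cite{Mor} treated subvarieties of abelian and semi-abelian varieties. Sun \cite{Sun} deduced the Borel hyperbolicity of the moduli space of curves from the Picard theorem of Cherry--Ru \cite{CR}, and asked about $\mathcal A_g^{[N]}$. For maps defined over a discretely valued $p$-adic field, Oswal--Shankar--Zhu \cite{OSZ} proved the extension theorem for Shimura varieties of abelian type. Under the same restriction and for large $p$, Bakker--Oswal--Shankar--Yao \cite{BOSY} proved it for all Shimura varieties, and for geometric period images under a good reduction hypothesis. Over $\C$ much more is known: by work of Cadorel--Deng--Yamanoi \cite{CDY}, which builds on \cite{Yam}, the conjecture holds under a hypothesis on the fundamental group alone.

\begin{defi}
Let $X$ be a smooth connected complex quasi-projective variety. A representation $\rho:\pi_1(X)\to\mathrm{GL}_N(\C)$ is \emph{reductive} if it is a sum of irreducible ones. It is \emph{large} if it has infinite image on the fundamental group of the normalization of every positive-dimensional closed subvariety. It is \emph{big} if this holds for the subvarieties through a very general point.

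A \emph{complex model} of a variety $U$ over $K$ is a variety $U_0\otimes_{k_0}\C$, where $U_0$ is a model of $U$ over a finitely generated subfield $k_0\subset K$ and $k_0\to\C$ is an embedding. We say that $U$ has a local system of a given kind if some complex model does.
\end{defi}

The main theorem of this paper is the non-archimedean counterpart of their result.

\begin{thmx}\label{A}
Let $U$ be a smooth connected quasi-projective variety of log general type over $K$ with a big reductive local system. There is a proper Zariski closed subset $Z\subset U$ such that every analytic map $\D^*\to U^{\an}$ whose image is not contained in $Z$ extends. Moreover, every analytic map from a smooth connected algebraic curve to $U$ is algebraic or has image in $Z$, and every non-constant map $\mathbb G_m^{\an}\to U^{\an}$ has image in $Z$.
\end{thmx}

There is no condition on the residue characteristic, on the reduction of $U$, or on the field of definition of the map. If the monodromy group has semisimple Zariski closure, then $U$ is automatically of log general type (Theorem~\ref{cdy}). We give two applications. The complex version of the first is due to Deng \cite{Deng}.

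\begin{thmx}\label{B}
Let $U$ be a smooth quasi-projective variety over $K$. Suppose that a complex model of $U$ carries a polarized complex variation of Hodge structure whose period map has discrete fibres. Then every analytic map $\D^*\to U^{\an}$ extends, and $U$ is $K$-analytically Borel and Brody hyperbolic.
\end{thmx}

The variation need not be geometric or integral, and its monodromy need not be discrete. Shimura varieties of torsion-free level are a special case, so Sun's question has a positive answer. The second application compares the complex and non-archimedean notions.

\begin{thmx}\label{C}
For a smooth projective variety $U$ over $K$ with a large reductive local system, the following are equivalent:
\begin{itemize}
\item[(i)] every morphism from an abelian variety to $U$ is constant;
\item[(ii)] $U$ is $K$-analytically Brody hyperbolic;
\item[(iii)] the complex model carrying the local system is Kobayashi hyperbolic.
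\end{itemize}
They imply that $U$ is $K$-analytically Borel hyperbolic.
\end{thmx}

As in \cite{CDY}, the proof of Theorem~\ref{A} splits into two cases, described in Section~\ref{recoll}. In the first, some representation is unbounded over a local field, and a ramified cover of the variety maps generically finitely to a semi-abelian variety. Section~\ref{nev} treats this case by adapting ideas of Noguchi--Winkelmann--Yamanoi \cite{NWY} and Yamanoi \cite{Yam}.

In the second case the representation is rigid and underlies a variation of Hodge structure. The complex proof then uses the curvature of the Hodge metric. Our substitute is Theorem~\ref{deg}: along any punctured disc, subbundles of the flat bundle of a de Rham local system have at most logarithmic degree. We prove it by extending a $\BB$-lattice across the puncture, which requires no Galois action on the disc. Rigid local systems are not known to be geometric, so it remains to show that our flat bundle comes from a de Rham local system. In Section~\ref{rigid} we do this by proving that the $p$-adic Riemann--Hilbert functor permutes a finite set of representations. This way of counting is borrowed from Esnault--Groechenig \cite{EG}.

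The local system is essential to the proof, and we do not settle the general conjecture. Over $\C$, a proof for surfaces has recently been given in \cite{GHX}.

\begin{ques}
Does Theorem~\ref{A} hold over $\C_p$ for every variety of log general type?
\end{ques}

\section{Recollections about big local systems}\label{recoll}

In this section $X$ is a smooth connected complex quasi-projective variety of positive dimension, and $\Gamma=\pi_1(X)$.

\begin{thm}[Cadorel--Deng--Yamanoi \cite{CDY}]\label{cdy}\leavevmode
\begin{itemize}
\item[(a)] If $X$ is of log general type and $\Gamma$ has a big reductive representation, then the positive-dimensional closed subvarieties not of log general type lie in a proper Zariski closed subset. If $\Gamma$ has a big representation with semisimple Zariski closure, then $X$ is of log general type.
\item[(b)] Let $\rho$ be a complex linear representation of $\Gamma$. After replacing $X$ by a smooth proper modification of a finite \'etale cover, $\rho$ is the pull-back of a big representation along a dominant morphism to a smooth quasi-projective variety.
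\item[(c)] Suppose that $\Gamma$ has a big, Zariski dense, unbounded representation into an absolutely simple group over a finite extension of $\Q_\ell$. Then there are a simple normal crossing compactification $(\bar X,D)$, a finite surjection $\pi:\bar\Sigma\to\bar X$ from a normal variety, and finitely many non-zero sections $\eta_i\in H^0(\bar\Sigma,\pi^*\Omega^1_{\bar X}(\log D))$ with the following properties. The map $\pi$ is \'etale at each point of $\Sigma=\pi^{-1}(X)$ where no $\eta_i$ vanishes. The quasi-Albanese map of a resolution of $\Sigma$ is generically finite onto its image.
\end{itemize}
\end{thm}

In (c), $\Sigma$ is the spectral cover and the $\eta_i$ are the non-zero differences of the spectral one-forms. By spreading out, the conclusion of (a) persists over every algebraically closed extension of $\C$.

Let $G$ be a split simple adjoint group over $\Q$, with Lie algebra $\mathfrak g$. Let $\cS$ be the set of isomorphism classes of representations $\Ad\circ\tau$, where $\tau:\Gamma\to G(\C)$ is big and Zariski dense. These representations are irreducible. The next lemma is a form of the dichotomy used in \cite{CDY}. We need it for all members of $\cS$ at once.

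\begin{lem}\label{dich}
If $\cS\neq\emptyset$, one of the following holds.
\begin{itemize}
\item[(I)] The hypothesis of Theorem~\ref{cdy}(c) is satisfied.
\item[(II)] The set $\cS$ is finite. Its members come from homomorphisms $\Gamma\to G(\bar\Q)$ that are bounded at all finite places. The sum $\bigoplus_{\rho\in\cS}\rho$ underlies a polarized complex variation of Hodge structure with generically immersive period map.
\end{itemize}
\end{lem}

\begin{proof}
Suppose that some trace of some $\Ad\circ\tau\in\cS$ is not an algebraic integer. The field generated by the entries of $\tau$ is finitely generated, so it embeds into a finite extension of some $\Q_\ell$ in which this trace is not integral. This gives (I).

Suppose now that all these traces are algebraic integers. Let $R$ be an irreducible component of $\mathrm{Hom}(\Gamma,G)_{\bar\Q}$ containing a big and Zariski dense $\tau$. View the generic point of $R$ as a complex point $\tau'$. Then $\ker\tau'\subset\ker\tau$, so $\tau'$ is big. It has infinite image and $\Ad\circ\tau'$ is irreducible, so it is Zariski dense. Hence its traces are algebraic, which means that the trace functions are constant on $R$. It follows that $\cS$ is finite, and that $R$ lies in the $\mathrm{Aut}(G)$-orbit of $\tau$. So $\tau$ is rigid, and we may take it over $\bar\Q$. A rigid Zariski dense representation underlies a polarized complex variation of Hodge structure \cite[Chapter~10]{Moc}.

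The set $\cS$ is stable under $\mathrm{Aut}(\C)$, so $\sum_{\rho\in\cS}\mathrm{tr}\,\rho$ takes values in $\Z$. The image of $\Gamma$ spans $\prod_\rho\End(\rho)$, so it contains a basis. It then lies in the $\Z$-span of the dual basis for the trace form. Thus it is discrete, and bounded at all finite places.

Pass to a finite \'etale cover on which the monodromy group is neat. By Griffiths \cite{Gri}, the period map to the quotient of the period domain by this discrete group extends to a proper map on a partial compactification. Its fibres are therefore algebraic. The monodromy on a fibre is discrete and relatively compact, hence finite. By bigness the general fibre has dimension zero.
\end{proof}

\section{Tools from Nevanlinna theory on covers of the punctured disc}\label{nev}

Put $\partial=z\,d/dz$, and let $|\cdot|_r$ be the Gauss norm of radius $r$. For meromorphic $x$ on $\D^*$ one has $|\partial x|_r\le|x|_r$. All estimates are for $r\to0$.

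\begin{thm}[L\"utkebohmert {\cite[\S2]{Lut}}]\label{lut}
A finite \'etale cover of degree $d$ of a disc of radius $r$ is trivial over the concentric disc of radius $br$, where $b>0$ depends only on $d$ and on the absolute value on $\Q$. A finite \'etale cover of $\D^*$ is a disjoint union of Kummer covers over a smaller punctured disc.
\end{thm}

So a map from $\D^*$ lifts to any finite \'etale cover of its target, after we shrink the disc and substitute $z^m$ for $z$. These operations do not affect whether the map extends.

\subsection{Heights}
Let $\cY\to\D^*$ be a finite map from a smooth connected curve, and let $\cM$ be the field of meromorphic functions on $\cY$. The derivation $\partial$ extends to $\cM$, with field of constants $K$. For $y\in\cY(K)$, let $e_y$ be the ramification index, and put
\[
w_y=\log^+(|z(y)|/r),\qquad N_{\ram}(r)=\sum_y(e_y-1)w_y .
\]
For each $r$ we use two kinds of valuations on $\cM$. The first is $v_y=w_y\ord_y$. The second is $v_\xi=-n_\xi\log|\cdot|_\xi$, where $|\cdot|_\xi$ is an extension of $|\cdot|_r$ of local degree $n_\xi$. Jensen's formula for the norm of $x\in\cM^\times$ reads
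\begin{equation}\label{jensen}
\sum_v v(x)=O(\log r).
\end{equation}
The usual formalism of heights and Weil functions therefore applies, with errors $O(\log r)$. We put $T(r,x)=\sum_v\max(0,-v(x))$. For a map $g$ from $\cY$ to a projective variety, $T_g(r,\mathcal L)$ is the height with respect to a line bundle $\mathcal L$, and $T_g$ is the height for a fixed ample bundle. If $E\in|\mathcal L|$ does not contain the image of $g$, we have the first main theorem
\begin{equation}\label{fmt}
\sum_y w_y\ord_y(g^*E)\le T_g(r,\mathcal L)+O(\log r).
\end{equation}

Suppose that a meromorphic function $x$ on $\D^*$ satisfies $T(r,x)=O(\log r)$ along a sequence $r\to0$. Then it has finitely many poles, and its Laurent series near $0$ has finitely many negative terms. Thus a map $f$ from $\D^*$ either extends, in which case $T_f=O(\log r)$, or satisfies $\log r=o(T_f)$.

\begin{lem}\label{lld}
There is a constant $C$, independent of $r$, such that $|\partial x|_\xi\le C|x|_\xi$ for all $x\in\cM$ and all $\xi$.
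\end{lem}

\begin{proof}
Enlarge $K$ so that it contains a point $z_0$ inducing $|\cdot|_r$. The disc $|z-z_0|<r$ contains no branch point, and no zero or pole of $x$ lies over it. By Theorem~\ref{lut}, each branch of $x$ is an invertible analytic function on $|z-z_0|<br$. Hence $|x'/x|\le(br)^{-1}$ at $z_0$.
\end{proof}

A logarithmic one-form $\omega$ is locally a combination of forms $d\log x_i$ with regular coefficients. So if $g$ avoids the boundary, then $|g^*\omega(\partial)|_\xi$ is bounded, and
\begin{equation}\label{forms}
T(r,g^*\omega(\partial))\le N_{\ram}+O(1).
\end{equation}
Likewise $T(r,\partial x)\le2T(r,x)+N_{\ram}+O(1)$.

\subsection{Maps to covers of semi-abelian varieties}

\begin{prop}\label{sab}
Let $\Sigma$ be a smooth quasi-projective variety of log general type over $K$. Let $(q,a):\Sigma\to Y\times A$ be generically finite onto its image, with $Y$ projective and $A$ semi-abelian. Let $g:\cY\to\Sigma^{\an}$ have Zariski dense image. Then $T_{q\circ g}+N_{\ram}+|\log r|$ is not $o(T_g)$.
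\end{prop}

\begin{proof}
Assume that it is. Let $\cM_0$ be the field of all $x\in\cM$ with $T(r,x)=o(T_g)$. It is stable under $\partial$ and algebraically closed in $\cM$. The map $g$ is a point $P\in\Sigma(\cM)$. Let $W$ be its Zariski closure in $\Sigma_{\cM_0}$. Then $W$ is geometrically irreducible, and $\dim W>0$ because $P$ is not defined over $\cM_0$.

Call a set of points $y$ \emph{small} if its sum of weights $w_y$ is $o(T_g)$. The ramification points form a small set, as do the poles of an element of $\cM_0$. Any finite collection of algebraic data over $\cM_0$ is defined over a finitely generated $K$-algebra. It can therefore be specialized at every $y$ outside a small set, and an $\cM$-point of a projective variety then has a value at $y$. We discard such small sets without comment.

\smallskip\noindent\emph{Step 1: a torsor.}
This step is Kolchin's argument from differential Galois theory. Put $Q=a(P)$, and let $H$ be its Zariski closure in $A_{\cM_0}$. By \eqref{forms}, the logarithmic derivative $u$ of $Q$ lies in $\mathrm{Lie}(A)\otimes\cM_0$. Let $\delta$ be the derivation on $A_{\cM_0}$ given by $\partial$ on coefficients plus the invariant vector field $u$. Then $(\delta\psi)(Q)=\partial(\psi(Q))$, so $H$ is $\delta$-stable.

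Over $\cM$, translation by $Q$ turns $\delta$ into differentiation of coefficients. An ideal stable under the latter is defined over $K$. Hence $H_\cM=Q+B$ for an irreducible $K$-subvariety $B\ni0$ of $A$. For $b\in B(K)$ we have $Q\in H-b$, so $H\subset H-b$ and $B+b\subset B$. Thus $B$ is a semi-abelian subvariety and $H$ is a $B$-torsor.

The image of $P$ in $Y\times A/B$ is an $\cM_0$-point. Since $g$ is Zariski dense, the fibre of $\Sigma$ over it is a base change of the generic fibre of $\Sigma$ over its image in $Y\times A/B$. This fibre is smooth, its components are of log general type, and its dimension is at most $\dim B$. It contains $W$, which dominates $H$. So $W$ is one of its components, and $a:W\to H$ is generically finite.

Choose a reduced divisor $\Delta\subset H$ outside which $a$ is finite \'etale. Choose a smooth projective toroidal compactification $\bar B$ of $B$ such that the closure $\bar\Delta$ of $\Delta$ in $\bar H=H\times^B\bar B$ contains no $B$-orbit. For this it suffices that the fan refine the normal fan of the Newton polytope of $\Delta$. The derivation $\delta$ is regular on $\bar H$, as one sees after translating by $Q$. A non-empty $\delta$-stable closed subscheme of $\bar H$ contains $Q\cdot b$ for some $b\in\bar B(K)$, and so contains the orbit $H\cdot b$. Therefore
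\begin{equation}\label{noinv}
\text{no non-empty $\delta$-stable closed subscheme is supported in $\bar\Delta$.}
\end{equation}

\noindent\emph{Step 2: if $Z\subset\bar H$ is closed of codimension at least two, then $\{y:Q(y)\in Z\}$ is small.}
Let $\mathcal H$ be ample on $\bar H$, and let $n=\dim H$. Let $V_j\subset H^0(\bar H,\mathcal H^m)$ consist of the sections $s$ for which $s,\delta s,\dots,\delta^{j-1}s$ vanish on $Z$ in local trivializations. The rule $s\mapsto\delta^js|_Z$ is a well-defined $\cM_0$-linear map $V_j\to H^0(Z,\mathcal H^m)$ with kernel $V_{j+1}$. Its target has dimension $O(m^{n-2})$. So for large $m$ there is a non-zero $s\in V_j$ with $j\ge cm^2$, where $c>0$ is independent of $m$.

We have $s(Q)\ne0$. At a point $y$ with $Q(y)\in Z$, the function $s(Q)$ and its first $j-1$ derivatives vanish. The $\mathcal H$-height of $Q$ is at most $CT_g$ for some $C$. The first main theorem, with coefficients in $\cM_0$, gives
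\[
cm^2\sum_{Q(y)\in Z}w_y\le CmT_g+o(T_g).
\]
Since $m$ is arbitrary, the claim follows.

\smallskip\noindent\emph{Step 3: poles of pluricanonical forms.}
Let $\omega_0$ be an invariant volume form on $H$, and let $\omega$ be a logarithmic $m$-canonical form on $W$. Put $\phi=\omega/(a^*\omega_0)^m$. We show that the set of poles of $\phi(P)$ is small.

Let $\bar W$ be the normalization of $\bar H$ in the function field of $W$, and let $\Theta\subset\bar W$ be a prime divisor. The form $\omega$ has a pole of order at most $m$ along $\Theta$, and no pole if $\Theta$ has a centre on $W$. If $\Theta$ lies over $\bar H\setminus H$, then $a^*\omega_0$ has a simple pole along it. Hence a polar divisor $\Theta$ of $\phi$ lies over a component of $\bar\Delta$, and either it is ramified over $\bar H$ or it has no centre on $W$.

A pole $y$ of $\phi(P)$ has $P(y)$ on such a $\Theta$. By Step 2 we may assume that $P(y)$ avoids any given proper closed subset of $\Theta$. If $\Theta$ has no centre on $W$, this forces $g(y)$ into the boundary of $\Sigma$, which is impossible. If $\Theta$ is ramified, a local equation $x$ of $\bar\Delta$ satisfies $\ord_yx(Q)\ge2$. Then $Q(y)$ lies in $\{x=\delta x=0\}$. This set has codimension at least two by \eqref{noinv}, so Step 2 applies again.

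\smallskip\noindent\emph{Step 4: conclusion.}
The ideals $(x,\delta x,\dots,\delta^kx)$ increase with $k$, and their union is $\delta$-stable. By \eqref{noinv}, on each member of a finite affine cover of $\bar H$ there is an identity
\[
1=\sum_{j\le k}\psi_j\,\delta^jx .
\]
For each $v$, the point $Q$ is $v$-integral in one of these charts, up to an error coming from the coefficients. These errors $\epsilon_v\ge0$ can be chosen with $\sum_v\epsilon_v=o(T_g)$. Hence $\min_{j\le k}v(\partial^j(x(Q)))\le\epsilon_v$. By Lemma~\ref{lld},
\[
v_\xi(x(Q))\le\epsilon_\xi+O(1),\qquad v_y(x(Q))\le ke_yw_y+\epsilon_y .
\]
For some $c$, the function $x^c\phi$ is integral over the coordinate ring of the chart. Therefore $T(r,\phi(P))$ is at most $o(T_g)$ plus a constant times the sum of $w_y$ over the poles of $\phi(P)$. By Step 3, $\phi(P)\in\cM_0$.

Since $W$ is of log general type, the functions $\phi$ generate its function field. So $P$ is defined over $\cM_0$, a contradiction.
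\end{proof}

\subsection{The unbounded case}
Fix an embedding of abstract fields $\C\subset K$. The ramification estimate in the next proof follows \cite{Yam}.

\begin{prop}\label{unb}
Let $X$ satisfy the hypothesis of Theorem~\ref{cdy}(c). There is a proper closed subset $Z\subset X$ such that every $f:\D^*\to X_K^{\an}$ with image not in $Z_K$ extends.
\end{prop}

\begin{proof}
Let $\Sigma'\to\Sigma$ be a resolution that is an isomorphism over the \'etale locus of $\pi$. Let $a:\Sigma'\to A$ be its quasi-Albanese map. Each $\eta_i$ defines a non-zero logarithmic form on $\Sigma'$, which comes from an invariant form on $A$. Let $B_i$ be the quotient of $A$ by the largest connected algebraic subgroup on which this form vanishes. The induced map $b_i:\Sigma'\to B_i$ is not constant.

If an invariant form restricts to zero on an irreducible subvariety, it does so on the subgroup generated by the differences of its points. So $b_i$ contracts every irreducible subvariety on which $\eta_i$ restricts to zero. In particular, it maps the zeros of $\eta_i$ to a finite set $\Xi_i$.

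Let $Z$ be a proper closed subset containing the subset of Theorem~\ref{cdy}(a), the branch locus of $\pi$, the images of the sets $b_i^{-1}(\Xi_i)$, and the image of the locus where $a$ is not quasi-finite. Suppose that $f$ is not contained in $Z_K$ and does not extend. Lift it to $g:\cY\to\Sigma_K'^{\an}$, where $\cY$ is a component of the normalized pull-back of $\Sigma$. Then $\log r=o(T_g)$. The Zariski closure $W$ of $g$ is of log general type and is generically finite over its image in $A$. By Proposition~\ref{sab}, applied to a resolution of $W$, it suffices to prove $N_{\ram}=o(T_g)$. Ramification occurs only over the zeros of the $\eta_i$, so we fix $i$ and count the points $y$ over the zeros of $\eta_i$.

Suppose that $g^*\eta_i\ne0$. Since $\eta_i$ is a section of $\pi^*\Omega^1_{\bar X}(\log D)$, the function $g^*\eta_i(\partial)$ is analytic on $\cY$ and vanishes at these points. It is bounded at all $\xi$. By \eqref{jensen} the count is $O(\log r)$.

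If $\eta_i$ restricts to zero on $W$, then $b_i(W)$ is a point outside $\Xi_i$, and there is nothing to count.

In the remaining case $g^*\eta_i=0$, but the form is non-zero on the closure $W'$ of $b_i(W)$. Let $n=\dim W'$ and $b\in\Xi_i\cap W'$, and let $u$ be the formal primitive of the form that vanishes at $b$. It is non-zero on each formal branch of $W'$. So $\widehat\cO_{W',b}/(u,\mathfrak m^j)$ has length $O(j^{n-1})$. Let $\mathcal H$ be ample on a compactification of $W'$. Counting dimensions gives a non-zero section of $\mathcal H^m$ lying in $(u,\mathfrak m^j)$, with $j/m$ as large as we like. At each $y$ over $b$ the pull-back of $u$ is zero, so this section vanishes to order at least $j$. By \eqref{fmt} the count is $o(T_g)$.
\end{proof}

\section{Degrees of subbundles of de Rham bundles}\label{hodge}

Let $F$ be a finite extension of $\Q_p$. Let $\bar\cX$ be a smooth projective $F$-variety, and let $\cX$ be the complement of a simple normal crossing divisor. Let $\LL$ be a de Rham $\Z_p$-local system on $\cX$ that is trivial modulo $p^4$. Its geometric local monodromies are quasi-unipotent, and hence unipotent.

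By Diao--Lan--Liu--Zhu \cite[\S3]{DLLZ}, $\LL$ determines a filtered vector bundle $\cV$ on $\bar\cX$ with an integrable logarithmic connection $\nabla$. The residues are nilpotent, the graded pieces are locally free, and Griffiths transversality holds. The construction commutes with tensor operations. On the pro-Kummer \'etale site there is a filtered horizontal isomorphism
\begin{equation}\label{comp}
\LL\otimes\cO\mathbb B_{\mathrm{dR},\log}\cong\cV\otimes\cO\mathbb B_{\mathrm{dR},\log}.
\end{equation}

Fix an embedding $F\subset K$ that induces on $F$ either the $p$-adic valuation or the trivial one. Frames of $\cV$ on a finite affinoid cover of $\bar\cX_K^{\an}$ define a norm, unique up to a bounded factor. Let $f:\D^*\to\cX_K^{\an}$ be analytic, and let $L\subset f^*\cV$ be a line subbundle. For a non-zero meromorphic section $s$ of $L$, put
\[
\deg(r,L)=\sum_yw_y\ord_y(s)-\log\|s\|_r .
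\]
This is well defined up to $O(\log r)$. If $L$ is the pull-back of an algebraic line subbundle, it is the corresponding height of $f$.

\begin{thm}\label{deg}
For every $f$ and $L$ there is a constant $C$ such that $\deg(r,L)\le C|\log r|$ for small $r$.
\end{thm}

\subsection{Reduction to horizontal lines}
On a chart, the connection pulls back to
\begin{equation}\label{conn}
\nabla_\partial=\partial+\sum_i\frac{\partial x_i}{x_i}A_i
\end{equation}
with bounded matrices $A_i$. Hence $\|\nabla_\partial s\|_r\le C\|s\|_r$ for all meromorphic sections $s$ of $f^*\cV$. Take a non-zero section $s$ of $L$, and let $m$ be maximal with
\[
\sigma=s\wedge\nabla_\partial s\wedge\dots\wedge\nabla_\partial^{m-1}s\ne0 .
\]
Then $\sigma$ spans a horizontal line $L'\subset f^*\bigwedge^m\cV$. We have $\ord_y\sigma\ge m\ord_ys$ and $\|\sigma\|_r\le C\|s\|_r^m$. Thus $m\deg(r,L)\le\deg(r,L')+O(\log r)$. Replacing $\LL$ by $\bigwedge^m\LL$, we assume from now on that $L$ is horizontal.

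\subsection{The trivially valued case}
Here $K$ has residue characteristic zero. Cover $\bar\cX$ by finitely many affine opens on which $\cV$ is trivial and the logarithmic cotangent bundle has a basis $d\log x_i$. We take each $x_i$ to be a unit or an equation of a boundary component. As affinoids we use the loci where the regular functions over $F$ are bounded by $1$. The norm is then independent of the chart.

On a closed annulus, choose a generator $s$ of $L$, and write $\nabla_\partial s=\alpha s$ with $\alpha$ analytic. Consider the coordinates of $s$ in the charts, their ratios, and the pull-backs of the $x_i$. For $r$ outside a finite set, each non-zero function $\phi$ in this list has a dominant monomial $cz^{\nu(\phi)}$, and $\nu(\phi)=0$ if $|\phi|_r=1$. In the residue field of $|\cdot|_r$ we then have $\partial\phi/\phi\equiv\nu(\phi)$.

Let $s_1$ be a largest coordinate of $s$. Then $\nu=\nu(s_1)$ is the slope of $\log\|s\|_r$ as a function of $\log r$. Divide $\nabla_\partial s=\alpha s$ by $s_1$ and reduce, using \eqref{conn}. We find that $\alpha-\nu$ reduces to an eigenvalue of $\sum_i\nu(x_i)\bar A_i$. Only indices with $|x_i|_r<1$ contribute. For these, the $\bar A_i$ are residues of the connection, so they commute and are nilpotent. Hence $|\alpha-\nu|_r<1$.

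The constant Laurent coefficient $\alpha_0$ of $\alpha$ therefore satisfies $|\alpha_0-\nu|<1$. Since $\Z$ injects into the residue field, $\nu$ does not depend on $r$. By Jensen's formula, $\deg(r,L)$ is an affine function of $\log r$ on each closed interval, hence everywhere. This proves the theorem in this case.

\subsection{Two lattices}
From now on $F\subset K$ induces the $p$-adic valuation. The preceding argument would now determine the slope only modulo $p$, so we use $\LL$. Fix a compatible system of primitive roots of unity $\zeta_{p^j}$, and let $t$ be Fontaine's corresponding element. A bar over a matrix or a vector denotes reduction modulo $t$.

Let $\mathrm{Spa}\,R\to\cX^{\an}$ be a map from an affinoid perfectoid space over $\C_p$. Put $\MM=(\LL\otimes\BB)(R)$. Let $\MM_0$ be the value of the crystal $(\cV,\nabla)$ on $\BB(R)$. That is, $\MM_0$ is the pull-back of $\cV$ along any lift of the map to $\BB(R)$, different lifts being compared by Taylor's formula. As in \cite[\S7]{Sch}, \eqref{comp} gives a functorial identification $\MM[1/t]=\MM_0[1/t]$.

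We need its local form. Cover $\bar\cX^{\an}$ by finitely many affinoids with logarithmic coordinates $x_i$ and with a frame $v_a\in\Fil^{h_a}\cV$ adapted to the filtration. On the perfectoid cover obtained by extracting roots of the $x_i$, put
\[
e_a=\exp\Big(-\sum_iy_i\nabla_{x_i\partial/\partial x_i}\Big)v_a,\qquad y_i=\log(x_i/[x_i^\flat]).
\]
These horizontal sections form a basis of $\MM_0$ lifting $(v_a)$. By transversality $e_a\in\Fil^{h_a}$, and in the associated graded module $(e_a)$ differs from $(v_a)$ by a unipotent matrix. So by \eqref{comp}, $(t^{-h_a}e_a)$ is a basis of $\LL\otimes\BB$. This holds over the boundary too, and the covers are quasi-compact. Hence:
\begin{equation}\label{bdd}
\parbox{0.85\textwidth}{At all geometric points, the matrix expressing $(t^{-h_a}e_a\bmod t)$ in a $\Z_p$-basis of $\LL$ is bounded by one constant, and so is its inverse.}
\end{equation}
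We also have $t^h\MM\subset\MM_0\subset t^{-h}\MM$, where $h=\max|h_a|$.

\subsection{Decompletion}
Let $\sA\subset\D$ be a closed disc or annulus centred at $0$, with radii in $|p|^\Z$. Let $\sA_\infty$ be its perfectoid cover with coordinate $z^{1/p^\infty}$. Let $\gamma$ be the automorphism $z^{1/p^j}\mapsto\zeta_{p^j}z^{1/p^j}$. Elements of $\BB(\sA_\infty)$ are series in the monomials $[z^\flat]^\lambda$, $\lambda\in\Z[1/p]$, with coefficients in $\BB(K)$. Separating integral and non-integral exponents gives
\[
\BB(\sA_\infty)=\tO(\sA)\oplus\tO(\sA)^\perp,\qquad\cO(\sA_\infty)=\cO(\sA)\oplus\cO(\sA)^\perp .
\]
The ring $\tO(\sA)$ is $t$-adically complete, with quotient $\cO(\sA)$ modulo $t$, so it is Noetherian. Since $\gamma[z^\flat]=e^t[z^\flat]$, the operator $(\gamma-1)/t$ preserves $\tO(\sA)$ and reduces to $\partial$. On $\cO(\sA)^\perp$, the operator $\gamma-1$ has an inverse of norm at most $|p|^{-1}$.

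Consider a finite free $\BB(\sA_\infty)$-module with a semilinear action of $\gamma$. Call a basis \emph{good} if the matrix $M$ of $\gamma$ has entries in $\tO(\sA)$ and $|\bar M-1|\le|p|^3$. The next lemma is the method of Sen and Faltings \cite{Fal}.

\begin{lem}\label{sen}\leavevmode
\begin{itemize}
\item[(a)] A basis with $|\bar M-1|\le|p|^3$ can be made good by a matrix $P$ with $|\bar P-1|<1$.
\item[(b)] Good bases of two $\gamma$-stable lattices in the same $\BB(\sA_\infty)[1/t]$-module differ by a matrix over $\tO(\sA)[1/t]$.
\end{itemize}
\end{lem}

\begin{proof}
A change of basis replaces $M$ by $P^{-1}M\gamma(P)$. Work first modulo $t$. Choose $Y$ over $\cO(\sA)^\perp$ with $(\gamma-1)Y=-\bar M^\perp$, and take $\bar P=1+Y$. The new matrix differs from $\bar M-\bar M^\perp$ by at most $|p|^3|Y|\le|p|^2|\bar M^\perp|$. Iterating, we reach $\bar M^\perp=0$.

Now let $\bar M$ and $\bar M'$ be matrices over $\cO(\sA)$ within $|p|^3$ of the identity. The operator
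\begin{equation}\label{op}
Y\longmapsto\bar M\gamma(Y)-Y\bar M'
\end{equation}
is a small perturbation of $\gamma-1$, so it is bijective on matrices over $\cO(\sA)^\perp$. If $M^\perp\equiv0$ modulo $t^j$, a suitable $P=1+t^jY$ therefore makes $M^\perp\equiv0$ modulo $t^{j+1}$. This proves (a).

In (b), the change of basis satisfies $M\gamma(P)=PM'$, and so does $P^\perp$. If $P^\perp\neq0$, its leading coefficient in $t$ lies in the kernel of \eqref{op}, which is impossible.
\end{proof}

\begin{lem}\label{nilp}
A vector bundle on a disc with a logarithmic connection of nilpotent residue $N$ at $0$ has, on a smaller disc, a frame in which $\nabla_\partial=\partial+N$. On any closed annulus centred at $0$ in that disc, every horizontal submodule is spanned by constant vectors.
\end{lem}

\begin{proof}
The coefficients of the gauge transformation are found recursively by inverting $j+\mathrm{ad}\,N$ for $j\ge1$. In rank $n$, the $j$-th coefficient has norm at most $C^j|j!|^{-2n}$. So the series converges near $0$.

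A horizontal submodule on an annulus is a subbundle. Taking its determinant, we may assume that it is a line. It maps isomorphically onto a trivial subquotient of the unipotent connection, so it has a horizontal generator $\sum s_jz^j$. Then $(j+N)s_j=0$, so $s_j=0$ for $j\ne0$.
\end{proof}

\subsection{The $p$-adic case}

\begin{proof}[End of the proof of Theorem~\ref{deg}]
\emph{Step 1: the \'etale lattice is defined on the whole disc.}
The monodromy of $f^*\LL$ is a pro-$p$ group. By Theorem~\ref{lut}, each $f^*\LL/p^j$ becomes constant near the puncture after we extract a $p$-power root of $z$. So $f^*\LL$ extends to a $\gamma$-equivariant local system on $\D_\infty$ that is trivial modulo $p^4$. We still call it $\LL$.

The higher cohomology of $\LL\otimes\widehat\cO^+$ on $\D_\infty$ is almost zero \cite[\S4]{Sch}. Hence the constant basis modulo $p^3$ lifts to a basis of $\LL\otimes\widehat\cO^+$, and then to a basis of $\LL\otimes\BB$. Make it good by Lemma~\ref{sen}(a), and let $\cE$ be its span over $\tO(\D)$. Modulo $t$, this good basis is orthonormal at every point for the norm defined by $\LL$.

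Put $\mathsf d=(\gamma-1)/t$, acting on $\cE[1/t]$. It satisfies $\mathsf d(\psi x)=\gamma(\psi)\mathsf dx+(\mathsf d\psi)x$. On any $\mathsf d$-stable lattice it therefore induces a logarithmic connection modulo $t$. The fibre of $\cE$ at $z=0$ is $\LL_0\otimes\BB(K)$. There $\gamma$ acts through a matrix $\mu\in\mathrm{GL}(\LL_0)$ with entries in $\Z_p$.

\smallskip\noindent\emph{Step 2: the de Rham lattice on annuli.}
Let $\sA\subset\D^*$ be an annulus. Since $\cX$ is smooth, the $F$-morphism $\mathrm{Spec}\,\cO(\sA)\to\cX$ lifts to a formal map $\tilde f$ over $\tO(\sA)$. Put $\cN=\tilde f^*\cV$. This is a free module, and its base change to $\BB(\sA_\infty)$ is $\MM_0$. The action of $\gamma$ is given by Taylor's formula for the two lifts $\tilde f$ and $\gamma\tilde f$. So it preserves $\cN$, and it equals $1+t\nabla_\partial$ modulo $t^2$. Thus $\cN$ is $\mathsf d$-stable, its bases are good, and
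\[
(\cN/t,\mathsf d)=(f^*\cV,\nabla_\partial)|_\sA .
\]
By Lemma~\ref{sen}(b), $\cN$ is independent of $\tilde f$ and is compatible with restriction to smaller annuli. The same lemma shows that $t^h\cE\subset\cN\subset t^{-h}\cE$ over $\sA$.

\smallskip\noindent\emph{Step 3: a stable lattice on the disc.}
Put
\[
\cE'=\{x\in\cE:\mathsf d^jx\in\cE\text{ for all }j\ge0\}.
\]
This is a $\mathsf d$-stable $\tO(\D)$-submodule. By Step 2, $\mathsf d^j(t^{2h}\cE)\subset\cE$ over an annulus. The same then holds over $\D$, because $\cO(\D)\to\cO(\sA)$ is injective. So $t^{2h}\cE\subset\cE'$.

Suppose that $x\in\cE'$ and $\psi x\in t\cE'$ with $\bar\psi\ne0$. The Leibniz rule and induction give $\mathsf d^jx\in t\cE$ for all $j$, that is, $x\in t\cE'$. So $\cE'/t$ is torsion-free over the principal ideal domain $\cO(\D)$. Hence $\cE'$ is free.

In particular $(\mu-1)/t$ preserves a lattice in the fibre at $z=0$. The characteristic polynomial of $\mu-1$ has coefficients in $\Z_p$, so this forces $\mu-1$ to be nilpotent. Consequently every $\mathsf d$-stable free lattice on a disc about $0$ has nilpotent residue modulo $t$.

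\smallskip\noindent\emph{Step 4: the de Rham lattice extends.}
On annuli put $\cN_j=\cN+t^{j-3h}\cE'$. Then $\cN_0=t^{-3h}\cE'$, and $\cN_j=\cN$ for $j\ge4h$. Also $t\cN_j\subset\cN_{j+1}\subset\cN_j$.

Suppose that $\cN_j$ comes from a $\mathsf d$-stable free lattice on a disc about $0$. Apply Lemma~\ref{nilp} to $\cN_j/t$. On each annulus in a smaller disc, the horizontal submodule $\cN_{j+1}/t\cN_j$ is spanned by a space of constant vectors. By compatibility, this space does not depend on the annulus. It spans a horizontal subbundle on the disc, whose inverse image is a $\mathsf d$-stable free lattice extending $\cN_{j+1}$.

By induction, $\cN$ extends to such a lattice on a disc $\D'$. After shrinking $\D'$, Lemma~\ref{nilp} shows that the horizontal line $L$ is generated on $\D'\setminus\{0\}$ by a section $s$ of $\cN/t$ over $\D'$. It remains to prove that $\|s\|_r\ge r^C$ for small $r$.

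\smallskip\noindent\emph{Step 5: comparison of norms.}
Apply the theory of elementary divisors over the discrete valuation ring $\tO(\D')_{(t)}$. We get a basis $(b_a)$ of $\cN$ over this ring such that $(t^{-h_a}b_a)$ is a basis of $\cE$. The denominators involved have no zeros on a small punctured disc, so these are bases over every small annulus. The exponents are the $h_a$, since they give the relative position of $\MM_0$ and $\MM$. The vectors $t^{-h_a}b_a\bmod t$ form a frame of $\cE/t$ that is meromorphic at $0$. So their matrix in the good basis, and its inverse, have norm $O(r^{-C})$.

Take a geometric point over the Gauss point of radius $r$, and lift it to one of the covers carrying a basis $(e_a)$. At this point write
\[
b_c=\sum_aP_{ac}e_a,\qquad t^{-h_c}b_c=\sum_aP'_{ac}\,t^{-h_a}e_a,\qquad P'_{ac}=t^{h_a-h_c}P_{ac}.
\]
Both matrices are invertible over $\BB$. Hence $\bar P_{ac}=0$ for $h_a<h_c$, and $\b{}$$\bar P'_{ac}=0$ for $h_a>h_c$. The diagonal blocks of $\bar P$ and $\bar P'$ are equal. By Step 1 and \eqref{bdd}, the inverse of $\bar P'$ has norm $O(r^{-C})$. As $\bar P'$ is block triangular, so do the inverses of its diagonal blocks.

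Write $s=\sum s_c\bar b_c$, where the $s_c$ are meromorphic at $0$. Let $k$ be the least $h_c$ with $s_c\ne0$. The coordinates of $s$ along the $v_a$ with $h_a=k$ are obtained by applying a diagonal block of $\bar P$ to $(s_c)_{h_c=k}$. Therefore, after increasing $C$,
\[
\|s\|_r\ge r^C\max_{h_c=k}|s_c|_r\ge r^{C'}
\]
for small $r$.
\end{proof}

\section{From rigid representations to de Rham local systems}\label{rigid}

We first arrange the fields. If $K$ has residue characteristic $p$, it contains $\bar\Q_p$. Otherwise choose any prime $p$, and enlarge $K$ so that it contains a trivially valued copy of the abstract field $\bar\Q_p$. This enlargement is harmless. It does not change heights, and an exceptional set over the larger field can be replaced by the Zariski closure of its points over the original one.

Let $k_0\to\C$ define the given complex model. The algebraic closure of $\bar\Q_pk_0$ in $K$ has the cardinality of the continuum, so we can identify it with $\C$ over $k_0$. From now on
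\[
\bar\Q_p\subset\C\subset K,
\]
and $\C$ has finite transcendence degree over $\bar\Q_p$. Every complex variety is then the geometric generic fibre of a family over a variety defined over a $p$-adic field.

We use three further results about varieties over finite extensions of $\Q_p$.
\begin{itemize}
\item[(R1)] There is an exact tensor functor $D_{\mathrm{dR}}$ from de Rham local systems on a smooth variety to regular algebraic flat bundles. It commutes with pull-back, and the \'etale and de Rham cohomologies are functorially isomorphic over $B_{\mathrm{dR}}$ \cite[Theorem~1.1]{DLLZ}. The bundle $\cV$ of Section~\ref{hodge} is the canonical extension of $D_{\mathrm{dR}}(\LL)$.
\item[(R2)] A geometrically irreducible $\bar\Q_p$-local system on a smooth geometrically connected variety is de Rham after twisting by a character of the Galois group of the ground field \cite{Pet}.
\item[(R3)] A line bundle of degree zero on a smooth projective curve over $\C_p$ is trivial, as an $\widehat\cO$-module, on the pro-finite-\'etale universal cover \cite{Heu}.
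\end{itemize}

\begin{prop}\label{perm}
Suppose that $X$ is in case (II) of Lemma~\ref{dich}. There are a finite extension $F$ of $\Q_p$, a smooth family $\cX\to S$ of smooth $F$-varieties with geometric generic fibre $X$, and a de Rham $\Q_p$-local system $\LL$ on $\cX$, such that $\bigoplus_{\rho\in\cS}\rho$ is a direct summand of the monodromy of $D_{\mathrm{dR}}(\LL)|_X$.
\end{prop}

\begin{proof}
\emph{Step 1: descent.}
Choose a family with a section and a relative normal crossing compactification. We freely enlarge $F$, shrink $S$, and pass to finite \'etale covers of $S$. We have $\pi_1^{\text{\'et}}(\cX)=\widehat\Gamma\rtimes\pi_1^{\text{\'et}}(S)$.

Each $\rho=\Ad\circ\tau\in\cS$ is bounded, so it extends continuously to $\widehat\Gamma$, with coefficients in a finite Galois extension $E\subset F$ of $\Q_p$. The absolute Galois group of $F(S)$ permutes the subvarieties of $X$. Its action on representations of $\widehat\Gamma$ therefore preserves bigness, and it preserves Zariski density. So it permutes the finite set $\cS$. The stabilizers are closed, hence open, and we may assume that the action is trivial.

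Conjugation then defines a continuous action of $\pi_1^{\text{\'et}}(\cX)$ on the algebra $\End(\rho)$ spanned by $\rho(\widehat\Gamma)$. It preserves the subgroup $G$ and its Lie algebra. After a finite cover of $S$, we obtain an extension $\tau:\pi_1^{\text{\'et}}(\cX)\to G(E)$.

For a representation $R$ of $G$, let $\LL_\tau(R)$ be the associated local system. By (R2), $\End\LL_\tau(\mathfrak g)$ is de Rham. Its tensor powers contain every irreducible $\LL_\tau(R)$, so all $\LL_\tau(R)$ are de Rham. Let $V_\tau(R)$ be the summand of $D_{\mathrm{dR}}(\LL_\tau(R))$ on which $E$ acts through $E\subset F$. Restricting the tensor functor $V_\tau$ to $X$ and taking monodromy gives a homomorphism
\[
\tau^\dagger:\Gamma\to G(\C).
\]
Choose one $\tau$ for each $\rho$, and put $\rho^\dagger=\Ad\circ\tau^\dagger$. We will show that $\rho\mapsto\rho^\dagger$ is an injection of $\cS$ into itself. It is then a bijection, and $\LL=\bigoplus\LL_\tau(\mathfrak g)$ has the required property.

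\smallskip\noindent\emph{Step 2: injectivity and bigness.}
Let $T\to X$ be a morphism from a smooth connected variety. Spread it out, together with any given horizontal sections or subbundles, and specialize to a general closed point of the base. This does not change geometric \'etale monodromy groups. By (R1), the space of horizontal sections of $V_\tau(R)$ on $T$ has dimension at most that of the $\pi_1(T)$-invariants of $\LL_\tau(R)$. The same holds for tensor products involving two homomorphisms $\tau$.

Taking $T=X$ and $\rho_1^\vee\otimes\rho_2$ shows that $\rho_1^\dagger\cong\rho_2^\dagger$ implies $\rho_1\cong\rho_2$. If $\rho^\dagger$ has finite monodromy on a subvariety, it is trivial on a smooth generically finite cover $T$ of that subvariety. Then $\rho$ is trivial on $T$, and so has finite monodromy on the subvariety. Hence $\rho^\dagger$ is big.

\smallskip\noindent\emph{Step 3: Zariski density.}
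Suppose that $\tau^\dagger$ is not Zariski dense. By Chevalley's theorem, $V_\tau(R)|_X$ has a horizontal line for some non-trivial irreducible $R$. Restrict to a curve whose fundamental group surjects onto $\Gamma$, specialize as in Step 2, and pass to a finite \'etale cover.

We obtain a curve $C$ over a $p$-adic field and a de Rham $\Z_p$-local system $\LL'$ on it, trivial modulo $p^4$. Its bundle $\cV'$ on $\bar C$ has a horizontal line subbundle $L$. Since $G$ is connected, the geometric monodromy is still Zariski dense in $G$. So $\LL'\otimes\C_p$ is geometrically a sum of irreducible representations of dimension $\dim R>1$.

The residues of $L$ vanish, so $\deg L=0$. Let $k$ be maximal with $L\subset\Fil^k\cV'$. The image of $L$ in $\mathrm{gr}^k\cV'$ is non-zero and is killed by the Higgs field. The graded form of \eqref{comp} therefore gives a non-zero map over $\C_p$,
\[
L\otimes\widehat\cO\longrightarrow\LL'\otimes\widehat\cO .
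\]
Let $\widetilde C$ be the universal pro-finite Kummer \'etale cover of $\bar C_{\C_p}$. The primitive comparison theorem in degree zero \cite{Sch}, applied to the finite covers, gives $H^0(\widetilde C,\widehat\cO)=\C_p$. By (R3), the sections of $L\otimes\widehat\cO$ on $\widetilde C$ then form a line, and they generate this sheaf. Their image is a line in $\LL'\otimes\C_p$ stable under geometric monodromy, a contradiction.
\end{proof}

\begin{thm}\label{simple}
Let $X$ be a smooth connected complex quasi-projective variety with a big, Zariski dense representation into a simple adjoint group. There is a proper closed subset $Z\subset X$ such that every $f:\D^*\to X_K^{\an}$ with image not in $Z_K$ extends.
\end{thm}

\begin{proof}
In case (I) of Lemma~\ref{dich} this is Proposition~\ref{unb}. In case (II), take $\cX$ and $\LL$ from Proposition~\ref{perm}. Choose a lattice in $\LL$, a finite \'etale cover $\cX'\to\cX$ trivializing it modulo $p^4$, and a projective simple normal crossing compactification $\bar\cX'$. Let $\cV$ be the associated bundle on $\bar\cX'$.

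Let $X'\to X$ be a component of the induced cover. Choose a projective simple normal crossing compactification $\bar X'$ that maps to $\bar\cX'_\C$. The pull-back of $\cV$ to $\bar X'$ has nilpotent residues. So it has as a direct summand the canonical extension $V$ of the variation of Hodge structure in Lemma~\ref{dich}.

The complex Hodge filtration extends to a filtration of $V$ by subbundles \cite{Schmid}. Let $\mathcal L$ be the tensor product of their determinants. Its Hodge metric is semipositive, is strictly positive where the period map is immersive, and has logarithmic growth at the boundary \cite{Gri,Schmid}. So $\mathcal L$ is big. Write a multiple of $\mathcal L$ as an ample divisor plus an effective divisor $E$, and let $Z$ be the image of $E\cap X'$ in $X$.

Suppose that $f$ is not contained in $Z_K$, and lift it to $X'$ by Theorem~\ref{lut}. The bundle $f^*\mathcal L$ is a line subbundle of $f^*\cV^{\otimes N}$ for some $N$. Theorem~\ref{deg}, applied to $\LL^{\otimes N}$, gives $T_f(r,\mathcal L)\le C|\log r|$. By \eqref{fmt}, $T_f=O(\log r)$, so $f$ extends.
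\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $X$ be the complex model, so that $U=X_K$, and let $\rho$ be the representation. On a finite \'etale cover, its Zariski closure $G$ is connected and reductive. Write $G^{\mathrm{ad}}=\prod G_i$ with $G_i$ simple.

By Theorem~\ref{cdy}(b), there is a smooth proper modification $X'$ of a finite \'etale cover of $X$, with dominant maps $q_i:X'\to Y_i$, such that the $G_i$-component of $\rho$ comes from a big, Zariski dense representation of $\pi_1(Y_i)$. Let $a:X'\to A$ be the quasi-Albanese map, and put
\[
\Phi=((q_i),a):X'\longrightarrow\prod Y_i\times A .
\]
On a component of a general fibre of $\Phi$, the monodromy is trivial in $G^{\mathrm{ad}}$ and finite in $G/[G,G]$. It is therefore finite. Since $\rho$ is big, $\Phi$ is generically finite onto its image.

Let $Z\subset X$ be a proper closed subset containing the subset of Theorem~\ref{cdy}(a) and the images of the following subsets of $X'$: the exceptional locus of the modification, the locus where $\Phi$ is not quasi-finite, and the preimages of the subsets $Z_i\subset Y_i$ given by Theorem~\ref{simple}.

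Suppose that $f$ is not contained in $Z_K$ and does not extend. By Theorem~\ref{lut} we may lift it to $g:\D^*\to X_K'^{\an}$. Each $q_i\circ g$ extends, so its height is $O(\log r)=o(T_g)$. A resolution $\Sigma$ of the Zariski closure of $g$ is of log general type, and $\Phi$ is generically finite on it. The map $g$ lifts to $\Sigma$. This contradicts Proposition~\ref{sab} with $\cY=\D^*$.

An analytic map from a smooth connected algebraic curve that is not contained in $Z_K$ therefore extends over the punctures. It is algebraic by rigid GAGA. Finally, the closure of the image of a non-constant algebraic map from $\mathbb G_m$ is not of log general type, so it lies in $Z_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $W$ be a resolution of a positive-dimensional closed subvariety of $U$. After enlarging $k_0$ and extending its embedding into $\C$, we get a complex model of $W$ carrying a variation with generically immersive period map. So $W$ is of log general type \cite{BC}. The monodromy is reductive \cite{Del}. It is big, because a variation with finite monodromy has constant period map by the theorem of the fixed part \cite{Schmid}.

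Let $f:\D^*\to U^{\an}$ be non-constant, and take for $W$ a resolution of its Zariski closure. The lift of $f$ is Zariski dense, so it extends by Theorem~\ref{A}. Hence analytic maps from smooth algebraic curves to $U$ are algebraic. By \cite[Theorem~3.1]{Sun}, this is equivalent to Borel hyperbolicity.

By \cite[Theorem~2.18]{JV}, Brody hyperbolicity can be tested on analytic maps from $\mathbb G_m$ and on morphisms from abelian varieties. These maps are algebraic. They are constant, since all positive-dimensional closed subvarieties of $U$ are of log general type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
For a complex projective variety with a large local system, three conditions are equivalent by Brunebarbe \cite{Bru}: it receives no non-constant map from an abelian variety, it contains no entire curve, and all its subvarieties are of general type. The first and third conditions are unchanged by extension of an algebraically closed ground field. With Brody's theorem, this gives the equivalence of (i) and (iii). Clearly (ii) implies (i).

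Assume (i). A resolution of any positive-dimensional subvariety is of general type. The pull-back of the local system to it is big, and it is reductive because pull-backs of harmonic bundles are harmonic. The argument for Theorem~\ref{B} now gives both Borel and Brody hyperbolicity.
\end{proof}

\begin{rmk}
The proof of Theorem~\ref{simple} never identifies the $p$-adic filtration on $D_{\mathrm{dR}}(\LL)$ with the complex Hodge filtration, nor $\rho^\dagger$ with $\rho$. Neither identification is needed, because Theorem~\ref{deg} bounds the degree of every line subbundle and Proposition~\ref{perm} treats all of $\cS$ at once.
\end{rmk}

\end{document}
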